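\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,booktabs}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\mass}{\operatorname{M}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dir}{\operatorname{dir}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{\MakeUppercase{Flat Norm Rounding in High Dimensions}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent The flat norm of an integral $d$-current can be minimized over integral or over real decompositions. On a mesh, the first problem is an integer program and the second is its linear relaxation. The two values were recently shown to agree in $\R^N$ up to an unspecified factor depending on $d$ and $N$. We prove that this factor is polynomial in the ambient dimension. At every scale, it is at most $C_dN^{d+3}$ on the cubical grid and at most $C_dN^{(3d+7)/2}$ for currents in $\R^N$. The same bounds hold for Plateau's problem, and they come from an explicit randomized rounding procedure. The main new result behind them is a \emph{coarsening theorem} that does not involve the ambient dimension at all. It states that when a mod $2$ cycle is pushed onto coarser and coarser random grids, the expected number of its singular cells, weighted by scale and summed over all scales, is bounded by its mass. This theorem also gives partial regularity of optimal flat norm decompositions mod $2$, and a bound on the total persistence of a multiscale barcode.
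\end{abstract}

\section{Introduction}\label{sec:intro}

A \emph{$d$-current} in $\R^N$ is a continuous linear functional on smooth $d$-forms. Integration over an oriented surface is the basic example. The \emph{mass} $\mass(T)$ and the \emph{boundary} $\partial T$ of a current extend the area and the boundary of a surface. A compactly supported current is \emph{normal} if it and its boundary have finite mass. It is \emph{integral} if it is also carried by a rectifiable set with integer multiplicities \cite{Federer1969}. The flat norm with scale $\lambda>0$ \cite{MV} of an integral $d$-current $T$ is
\begin{equation}\label{eq:flat}
\F_\lambda(T)=\inf_S\,\{\mass(T-\partial S)+\lambda\mass(S)\},
\end{equation}
where $S$ ranges over normal $(d+1)$-currents. We write $\F^{\Z}_\lambda(T)$ for the infimum over integral $S$.

In applications, $T-\partial S$ is a denoised copy of $T$, so one wants it to be integral. Ibrahim, Krishnamoorthy, and Vixie \cite{IKV} formulated the integral problem on a simplicial complex as an integer program and showed that it is NP-hard. They also showed that its linear relaxation is exact when the complex has no relative torsion, and asked whether efficient approximation is possible when there is torsion. That case cannot be avoided once the codimension exceeds one. Even a mesh of a cube in $\R^3$ contains M\"obius strips if it is fine enough.

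We therefore ask how much is lost in rounding a real decomposition to an integral one. Gennaioli, Marinucci, Rindler, and Turnbull \cite{GMRT} have recently proved that in Euclidean space the loss is bounded in terms of $d$ and $N$ alone. Their theorem rests on a theorem of R.~Young \cite{RYoung}, and neither result comes with a rate of growth in $N$. This rate matters for low dimensional sets in a high dimensional space, the setting that motivated \cite{IKV}. Estimates that compare a cube of the grid with all of its $3^N-1$ neighbors cannot give a polynomial rate.

\subsection{Our Contributions}

We prove a \emph{rounding theorem} (Theorem~\ref{thm:round}). A real $(d+1)$-chain on the $N$-dimensional grid whose boundary is integral can be replaced by an integral chain with the same boundary, at the price of a factor $C_dN^{d+3}$ in mass. The factor does not depend on the size of the chain or on the denominators of its coefficients. As a consequence,
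\[
\F_\lambda(T)\le \F^{\Z}_\lambda(T)\le C_dN^{(3d+7)/2}\,\F_\lambda(T)
\]
for every integral $d$-current $T$ in $\R^N$ and every $\lambda>0$. We do not claim that these exponents are optimal.

The central step is the \emph{coarsening theorem} (Theorem~\ref{thm:coarse}). We measure the failure of a cubical cycle to be a manifold by the Betti numbers of the links of its cells. We show that such singularities can be removed by random coarsening only if mass is cancelled at the same or a later scale. The resulting inequality has a constant that depends only on the dimension of the cycle. Its proof uses the Mayer--Vietoris sequence and a downward induction on the dimension of cells.

The coarsening theorem has two further consequences. Optimal flat norm decompositions of mod $2$ cycles are homology manifolds outside a small fraction of their cells when $\lambda N$ is small, in every codimension (Corollary~\ref{cor:regular}). Also, the topology of a cycle at all scales is recorded by a barcode whose expected total persistence is bounded by the mass (Corollary~\ref{cor:barcode}).

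\subsection{Work on Related Problems}

Dey, Hirani, and Krishnamoorthy \cite{DHK} proved that a boundary matrix is totally unimodular exactly when there is no relative torsion. Federer \cite{Federer1974} showed that least real and least integral fillings have equal mass when the fillings have dimension one or codimension one. Equality fails for curves in $\R^4$, by examples of L.~C.~Young \cite{LCYoung}, Morgan \cite{Morgan}, and White \cite{White1984}.

R.~Young \cite{RYoung} proved that a mod $\nu$ cycle in $\R^N$ lifts to an integral cycle of comparable mass, with a constant depending on $\nu$ and $N$. His proof decomposes the cycle into uniformly rectifiable pieces and applies the theory of David and Semmes. The closest work to ours is that of Gennaioli et al.~\cite{GMRT}, who reduced the case of arbitrary real coefficients to Young's theorem for $\nu=2$. \emph{We use their reduction.} The concave weight, the half-integral rounding, and the branching functional of Section~\ref{sssec:half} are theirs. We include a proof because we need the dependence on $N$. They also report that their formal verification contains a proof of the case $\nu=2$ that avoids uniform rectifiability, to be described elsewhere. We have not compared that argument with ours.

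Averaging over translates of a grid is a standard way to prove deformation theorems \cite{White1999}. Telescoping a sequence of dyadic deformations appears in \cite{RYoung}, where by itself it gives a bound with a logarithmic loss. Passing orientations from coarse scales to fine ones, away from a sparse family of bad cubes, is a discrete counterpart of the corona construction in that paper. What we add is a purely homological choice of the bad cubes, and a count of them that is independent of $N$.

\section{Definition of Cubical Flat Norm and Coarsening}\label{sec:def}

Let $K$ be the cubical complex on $\R^N$ with vertex set $\Z^N$. For a cell $\sigma$, let $\dir\sigma\subset\{1,\dots,N\}$ be the set of coordinate directions that it spans. All chains are finite. The mass of a chain $z$ is $\mass(z)=\sum_\sigma|z(\sigma)|\vol(\sigma)$. For coefficients in $\Z_2$ we set $|1|=1$, and for coefficients in $\R/\Z$ we let $|a|$ be the distance to the nearest integer. For an integral $d$-chain $T$ on $K$, we define $F_\lambda(T)$ and $F_\lambda^{\Z}(T)$ by Equation~\eqref{eq:flat}, with $S$ ranging over real and over integral chains on $K$, respectively.

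Throughout, $m\ge1$ is a fixed integer, which will be $d+1$ in the rounding theorem. We write $x\lesssim y$ if $x\le Cy$ for a constant $C$ that \emph{depends only on $m$}.

\subsection{Random coarsening of the grid}

We define random rectangular grids $K=K_0,K_1,K_2,\dots$ by doubling the spacing in one direction at a time. \emph{Step} $t=kN+i-1$, where $k\ge0$ and $1\le i\le N$, has \emph{direction} $i$ and belongs to \emph{round} $k=k(t)$. Before this step, the $i$th coordinates of the vertices form a coset $G$ of $2^k\Z$. An independent fair coin selects one of the two cosets $G'\subset G$ of $2^{k+1}\Z$, and $K_{t+1}$ is obtained by replacing $G$ with $G'$.

The cellular map $p_t\colon K_t\to K_{t+1}$ changes only the $i$th coordinate. For $x\in G'$, it collapses $[x,x+2^k]$ to $x$ and stretches $[x+2^k,x+2^{k+1}]$ onto $[x,x+2^{k+1}]$. A cell \emph{survives} if its dimension is preserved. A cell with $i\notin\dir\sigma$ survives and keeps its volume. A cell with $i\in\dir\sigma$ survives with probability $1/2$, and then its volume doubles. Thus the volume of each cell is preserved in expectation.

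A cell $\tau$ of $K_{t+1}$ with $i\in\dir\tau$ is the image of exactly one cell. If $i\notin\dir\tau$, it is the image of exactly three cells,
\[
\tau_0=\tau,\qquad \tau_1=\tau+2^ke_i,\qquad \tau_*=\tau+[0,2^k]e_i .
\]
We regard chains on $K_{t+1}$ as chains on $K_t$ by subdivision, which preserves mass. Define $h_t(\tau_1)=\tau_*$, oriented so that $\tau_1$ appears positively in its boundary, and let $h_t$ vanish on all other cells. Then
\begin{equation}\label{eq:homotopy}
\mathrm{id}-p_t=\partial h_t+h_t\partial,\qquad \mass(h_tz)\le 2^{k(t)}\mass(z).
\end{equation}
The identity is immediate for $N=1$, and follows in general by taking products.

We call $K^k=K_{kN}$ the grid at \emph{level} $k$. Its cubes have side $2^k$. Let $P_k\colon K^k\to K^{k+1}$ be the composite of the steps of round $k$, and let $H_k=\sum_t h_tp_{t-1}\cdots p_{kN}$, summed over those steps. For chains $z$ of dimension at most $m$,
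\begin{equation}\label{eq:roundhomotopy}
\mathrm{id}-P_k=\partial H_k+H_k\partial,\qquad \mass(H_kz)\lesssim N2^k\mass(z).
\end{equation}
An edge of $K^k$ survives to level $l\ge k$ with probability $2^{k-l}$. Hence every finite chain of positive dimension is almost surely sent to zero after finitely many steps.

\begin{lemma}\label{lem:telescope}
Let $r_t$ be real $m$-chains on $K_t$ that vanish for large $t$. Then
\[
z=r_0-\sum_t(p_tr_t-r_{t+1})-\sum_t h_t\partial r_t
\]
is a cycle. The same holds for chains $r_k$ on $K^k$, with $P_k$ and $H_k$ in place of $p_t$ and $h_t$.
\end{lemma}

\begin{proof}
We have $z=\sum_t(r_t-p_tr_t-h_t\partial r_t)=\sum_t\partial h_tr_t$.
\end{proof}

\section{Coarsening Theorem}\label{sec:coarse}

Homology in this section has coefficients in $\Z_2$. We write $\beta(C)$ for the total dimension of the homology of a finite chain complex $C$. For a finite cubical complex $Z$ and a cell $\sigma\in Z$, let $C(\sigma,Z)$ be the quotient of the chain complex of $Z$ by the cells that do not contain $\sigma$. Up to a shift of degree, its homology is the reduced homology of the link of $\sigma$.

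\begin{definition}
The \emph{defect} of a cell $\sigma\in Z$ is $s(\sigma,Z)=\beta(C(\sigma,Z))-1$. We set $s(\sigma,Z)=0$ for $\sigma\notin Z$, and $s(Z)=\sum_\sigma s(\sigma,Z)$. A vertex of $Z$ is \emph{regular} if every cell containing it, including the vertex itself, has defect zero. Otherwise it is \emph{singular}.
\end{definition}

Let $A$ be a mod $2$ $m$-cycle on $K$. Put $A_0=A$ and $A_{t+1}=p_tA_t$. Let $X_t$ be the complex formed by the $m$-cells of $A_t$ and their faces, and write $A^k=A_{kN}$ and $X^k=X_{kN}$. For $\sigma\in X_t$, the restriction of $A_t$ is a nonzero cycle of top degree in $C(\sigma,X_t)$. So $s(\sigma,X_t)\ge0$, with equality exactly when this cycle generates all of the homology. In particular, $m$-cells have defect zero.

A \emph{collision} at step $t$ is a cell $\tau$ of $K_{t+1}$, not spanning the direction of the step, such that $\tau_0,\tau_1\in X_t$ and $\tau_*\notin X_t$. Let $\mu_k$ be the number of collisions of all dimensions in round $k$. Finally, let
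\[
M_k=\E\,\mass(A^k).
\]
Volume is preserved in expectation, and cells of $A_t$ cancel exactly at the $m$-dimensional collisions. Hence $\mass(A)=M_0\ge M_1\ge\cdots$.

\begin{theorem}[{\bf Coarsening Theorem}]\label{thm:coarse}
For every $N$, every mod $2$ $m$-cycle $A$ on $K$, and every $k\ge0$,
\begin{equation}\label{eq:pointwise}
2^{mk}\,\E\bigl[s(X^k)+\mu_k\bigr]\ \lesssim\ \sum_{l\ge k}2^{k-l}\,(M_l-M_{l+1}).
\end{equation}
Consequently,
\begin{equation}\label{eq:packing}
\sum_{k\ge0}2^{mk}\,\E\bigl[s(X^k)+\mu_k\bigr]\ \lesssim\ \mass(A).
\end{equation}
\end{theorem}

\begin{remark}
Counting cells gives $2^{mk}\E\,s(X^k)\lesssim\mass(A)$ for each single $k$. Equation~\eqref{eq:packing} says that the same bound holds for the sum over all scales. It takes the place of the Carleson packing conditions of uniform rectifiability, but it requires no density or minimality assumption on $A$.
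\end{remark}

\subsection{Proof of the Coarsening Theorem}

We first show that the defects of $j$-cells add up when the cells are identified, and that a collision creates new defect. The errors come only from cells of dimension greater than $j$. Since all defect eventually disappears, these errors bound both the defects and the collisions in dimension $j$.

\subsubsection{Collapsing in one direction}

\begin{lemma}\label{lem:step}
Fix a step $t$ with direction $i$, and put $X=X_t$, $Y=p_t(X)$, and $X'=X_{t+1}$.
\begin{enumerate}
\item[(a)] Every surviving cell of $X$ lies in a surviving $m$-cell of $X$. Moreover $X'\subset Y$, and every cell of $Y\setminus X'$ is contained in an $m$-dimensional collision.
\item[(b)] If $\sigma\in X$ survives and $i\in\dir\sigma$, then $s(p_t\sigma,Y)=s(\sigma,X)$.
\item[(c)] Let $\tau$ be a cell of $K_{t+1}$ with $i\notin\dir\tau$ and $\dim\tau<m$. Let $c(\tau)$ be the number of collisions that strictly contain $\tau$. Then
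\[
s(\tau,Y)\ \ge\ s(\tau_0,X)+s(\tau_1,X)-s(\tau_*,X)+2\cdot\mathbf 1[\tau\text{ is a collision}]-c(\tau).
\]
\item[(d)] In the setting of (c), if no collision contains $\tau$ and $\tau_0,\tau_1,\tau_*$ have defect zero in $X$, then $s(\tau,Y)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma\in X$ survive, and let $Q\supset\sigma$ be an $m$-cell of $X$. If $Q$ is collapsed, then $Q=\rho_*$ and $\sigma$ lies in $\rho_0$ or $\rho_1$. Since $A_t$ is a cycle, that facet lies in another $m$-cell of $X$, and this other cell survives. Thus $Y$ is the union of its $m$-cells. Those that do not appear in $A_{t+1}$ are the ones with two preimages, which are collisions. This proves (a). In (b), $p_t$ is a bijection between the cells containing $\sigma$ and the cells containing $p_t\sigma$.

For (c) and (d), let $W$ be the quotient of the chain complex of $X$ by the cells that contain neither $\tau_0$ nor $\tau_1$. Then $p_t$ induces a surjective chain map $W\to C(\tau,Y)$. Its kernel has a basis consisting of the cells $\rho_*\in X$ and the sums $\rho_0+\rho_1$ with $\rho_0,\rho_1\in X$, where $\rho\supseteq\tau$. The elements $\rho_*$ and $\rho_0+\rho_1$ with $\rho_*\in X$ span the mapping cone of an isomorphism, which is acyclic. The remaining basis elements correspond to the collisions containing $\tau$. Therefore
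\begin{equation}\label{eq:kernel}
\bigl|\beta(C(\tau,Y))-\beta(W)\bigr|\le\#\{\text{collisions containing }\tau\}.
\end{equation}

If at most one of $\tau_0,\tau_1$ belongs to $X$, then $W\to C(\tau,Y)$ is an isomorphism and both claims are clear. If $\tau_*\in X$, we have the Mayer--Vietoris sequence
\[
0\to W\to C(\tau_0,X)\oplus C(\tau_1,X)\to C(\tau_*,X)\to0 .
\]
It gives $\beta(W)-1\ge s(\tau_0,X)+s(\tau_1,X)-s(\tau_*,X)$, and (c) follows from \eqref{eq:kernel}. If the three defects vanish, each of the three local homologies is generated by the restriction of $A_t$. The last map is then onto in homology, so $\beta(W)=1$. This gives (d).

Finally, suppose that $\tau$ is a collision. Then $W=C(\tau_0,X)\oplus C(\tau_1,X)$. Since $\dim\tau<m$, both $\tau_0$ and $\tau_1$ are boundaries in $W$. Dividing $W$ by the span of $\tau_0+\tau_1$ therefore raises $\beta$ by one. The map from this quotient onto $C(\tau,Y)$ has a kernel of dimension $c(\tau)$. Hence $\beta(C(\tau,Y))\ge s(\tau_0,X)+s(\tau_1,X)+3-c(\tau)$, which is (c).
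\end{proof}

\subsubsection{Bounding the defects and the collisions}

Fix a set $J$ of $j<m$ directions. Let $s_J(t)$ be the total defect of the cells of $X_t$ with direction set $J$, and let $\mu_J(t)$ be the number of collisions at step $t$ with direction set $J$. Let $v_J(t)$ be the volume of such a cell in $K_t$. It is not random, and it lies between $2^{jk}$ and $2^{j(k+1)}$ for $kN\le t\le(k+1)N$.

In the notation of Lemma~\ref{lem:step}, passing from $Y$ to $X'$ lowers the defect of $\tau$ by at most the number of cells of $Y\setminus X'$ that contain $\tau$. Let $e_J(t)$ be the sum of these numbers over all $\tau$ with $\dir\tau=J$. When $i\notin J$, add to it the sum of $s(\tau_*,X)+c(\tau)$ over the same cells. A cell of dimension at most $m$ has at most $3^m$ faces, so part (a) of the lemma gives
\begin{equation}\label{eq:error}
\sum_{|J|=j}e_J(t)\ \le\sum_{|J'|=j+1,\ i\in J'}s_{J'}(t)\ +\ 2\cdot9^m\sum_{|J'|>j}\mu_{J'}(t).
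\end{equation}
Here $s_{J'}$ and $\mu_{J'}$ are defined in the same way for $|J'|=m$, where $s_{J'}=0$. We also have
\begin{equation}\label{eq:drift}
v_J(t+1)\,\E\,s_J(t+1)\ \ge\ v_J(t)\,\E\,s_J(t)+v_J(t+1)\,\E\bigl[\mu_J(t)-e_J(t)\bigr].
\end{equation}
For $i\notin J$ this follows from part (c). For $i\in J$ it follows from part (b), because each cell survives with probability $1/2$, the volume doubles, and $\mu_J(t)=0$.

The defect $s(X_t)$ is at most $9^m$ times the number of $m$-cells of $X_t$, and the expectation of that number is at most $2^{-mk(t)}\mass(A)$. Since $j<m$, we get $v_J(t)\E\,s_J(t)\to0$. Summing \eqref{eq:drift} from $t$ to infinity yields
\begin{equation}\label{eq:future}
v_J(t)\,\E\,s_J(t)+\sum_{u\ge t}v_J(u+1)\,\E\,\mu_J(u)\ \le\ \sum_{u\ge t}v_J(u+1)\,\E\,e_J(u).
\end{equation}
For $0\le j\le m$, define
\[
a_j(k)=\sum_{|J|=j}\Bigl(\max_{k(t)=k}\E\,s_J(t)+\sum_{k(t)=k}\E\,\mu_J(t)\Bigr).
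\]
A fixed set $J'$ appears in the first sum on the right of \eqref{eq:error} in only $j+1$ of the $N$ steps of a round. This is why $N$ does not enter the estimate. Equations \eqref{eq:error} and \eqref{eq:future} now give, for $j<m$,
\begin{equation}\label{eq:recursion}
2^{jk}a_j(k)\ \lesssim\ \sum_{l\ge k}2^{jl}\sum_{j'>j}a_{j'}(l).
\end{equation}

Put $D_k=\sum_{l\ge k}2^{(m-1)l}a_m(l)$, which is nonincreasing in $k$. We claim that $2^{(m-1)k}a_j(k)\lesssim D_k$ for all $j$. This is clear for $j=m$, and it is \eqref{eq:recursion} for $j=m-1$. For $j\le m-2$, downward induction and \eqref{eq:recursion} give
\[
2^{jk}a_j(k)\lesssim\sum_{l\ge k}2^{(j-m+1)l}D_l\le 2\cdot2^{(j-m+1)k}D_k ,
\]
which proves the claim.

An $m$-dimensional collision in round $l$ cancels mass at least $2^{ml}$, so $2^{ml}a_m(l)\le M_l-M_{l+1}$. Therefore
\[
2^{mk}\sum_{j=0}^m a_j(k)\lesssim2^kD_k\le\sum_{l\ge k}2^{k-l}(M_l-M_{l+1}).
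\]
This implies \eqref{eq:pointwise}, and summing over $k$ gives \eqref{eq:packing}. \qed

\subsection{Optimal Decompositions and Barcodes}

\begin{corollary}\label{cor:regular}
Let $T$ be a mod $2$ $m$-cycle on $K$, and let $S$ minimize $\mass(T-\partial S)+\lambda\mass(S)$ among mod $2$ chains on $K$. Then the support $X$ of $A=T-\partial S$ satisfies
\[
s(X)\ \lesssim\ \lambda N\log\Bigl(2+\frac1{\lambda N}\Bigr)\mass(A).
\]
\end{corollary}

\begin{proof}
By \eqref{eq:homotopy}, $A^l=A-\partial S_l$ with $S_l=\sum_{t<lN}h_tA_t$, and $\E\,\mass(S_l)\le N2^l\mass(A)$. Comparing $S$ with $S+S_l$ gives $M_0-M_l\le\min\{1,\lambda N2^l\}\mass(A)$. Now apply \eqref{eq:pointwise} with $k=0$, using $M_l-M_{l+1}\le M_0-M_{l+1}$.
\end{proof}

The homology of the sequence
\[
X_0\to p_0(X_0)\hookleftarrow X_1\to p_1(X_1)\hookleftarrow\cdots
\]
is a zigzag module, so it has a barcode \cite{CdS}. Almost surely, the sequence is eventually empty and all bars are finite. We say that a bar has \emph{scale} $2^k$ if it ends in round $k$.

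\begin{corollary}\label{cor:barcode}
For every mod $2$ $m$-cycle $A$ on $K$, we have $\ \E\sum_{\text{bars}}(\text{scale})^m\lesssim\mass(A)$.
\end{corollary}

\begin{proof}
The number of bars that start or end at an arrow is the sum of the dimensions of its kernel and cokernel. For $X_t\to p_t(X_t)$, this is at most the number of collisions at step $t$, by the proof of \eqref{eq:kernel} applied to the whole chain complex. For the inclusion of $X_{t+1}$, it is at most $3^m$ times that number, by Lemma~\ref{lem:step}(a). The claim follows from \eqref{eq:packing}.
\end{proof}

\section{Rounding Theorem}\label{sec:round}

We now return to the comparison of real and integral decompositions.

\begin{theorem}[{\bf Rounding Theorem}]\label{thm:round}
For every $d\ge0$ there is a constant $C_d$ such that the following hold for all $N$ and all $\lambda>0$.
\begin{enumerate}
\item[(a)] If $S$ is a real $(d+1)$-chain on $K$ and $\partial S$ is integral, then there is an integral chain $S'$ on $K$ with
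\[
\partial S'=\partial S\quad\text{and}\quad\mass(S')\le C_dN^{d+3}\mass(S).
\]
\item[(b)] Every integral $d$-chain $T$ on $K$ satisfies $F^{\Z}_\lambda(T)\le C_dN^{d+3}F_\lambda(T)$.
\item[(c)] Every integral $d$-current $T$ in $\R^N$ satisfies $\F^{\Z}_\lambda(T)\le C_dN^{(3d+7)/2}\,\F_\lambda(T)$. If $T$ is a boundary, its least integral filling mass is at most $C_dN^{(3d+7)/2}$ times its least normal filling mass.
\end{enumerate}
\end{theorem}

\begin{remark}
Parts (a) and (b) also hold in any box of the grid, since the nearest point projection onto the box is cellular and does not increase mass. They therefore bound the integrality gaps of the linear programs for optimal bounding chains and for the flat norm on a box of any size.
\end{remark}

\begin{remark}
The proof of (a) is a randomized procedure whose output satisfies the bound in expectation. It uses only coarsening, rounding of single coefficients, and linear algebra in links. It works with the cells that carry a nonzero coefficient and their faces, so it never enumerates the surrounding $N$-dimensional grid.
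\end{remark}

\subsection{Proof of the Rounding Theorem}

Let $m=d+1$. We first lift a mod $2$ cycle to an integral cycle. The coarsening theorem allows us to orient the cycle at all scales at once, with few disagreements, and Lemma~\ref{lem:telescope} turns these orientations into a lift. We then reduce real coefficients to this case, and finally pass to flat norms and to currents.

\subsubsection{Passing orientations from coarse grids to fine grids}

We keep the notation of Section~\ref{sec:coarse}. An \emph{orientation} at a vertex $v$ of $X_t$ is an integral chain $o_v$ with coefficient $\pm1$ on each $m$-cell of $X_t$ containing $v$, and coefficient $0$ elsewhere. It is \emph{coherent} if $\partial o_v$ vanishes on every $(m-1)$-cell containing $v$.

\begin{lemma}\label{lem:orient}
A regular vertex has exactly two coherent orientations. Coherent orientations at two adjacent regular vertices of $X_t$ agree on all, or on none, of the $m$-cells containing the edge between them.
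\end{lemma}

\begin{proof}
Let $v$ be regular. An $(m-1)$-cell with $g$ cofaces has defect $g-2$, so every $(m-1)$-cell containing $v$ has exactly two cofaces. For any $\sigma\ni v$, the $m$-cells containing $\sigma$ are connected through $(m-1)$-cells containing $\sigma$, because each component is a cycle of $C(\sigma,X_t)$. This proves the second statement, and shows that there are at most two coherent orientations.

The integral version of $C(v,X_t)$ has no rational homology outside degree $m$, by the universal coefficient theorem. Comparing Euler characteristics shows that it has a nonzero $m$-cycle. The coefficients of this cycle have equal absolute values on adjacent cells, and hence on all cells. Dividing by this value gives a coherent orientation.
\end{proof}

\begin{lemma}\label{lem:inherit}
Let $w$ be a vertex of $p_t(X_t)$ that lies in no collision of step $t$. Suppose that those of $w_0,w_1$ that belong to $X_t$ are regular. Then $w$ is a regular vertex of $X_{t+1}$. For every coherent $o_w$, these preimages have coherent orientations that agree with $o_w$ on surviving $m$-cells, and that agree with each other on the $m$-cells containing $w_*$.
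\end{lemma}

\begin{proof}
By Lemma~\ref{lem:step}(a), the complexes $p_t(X_t)$ and $X_{t+1}$ have the same cells containing $w$. Parts (b) and (d) of that lemma show that $w$ is regular. If only one preimage belongs to $X_t$, the cells containing it correspond bijectively to those containing $w$, and we pull back $o_w$. If both belong to $X_t$, then so does the edge $w_*$. Choose coherent orientations at $w_0$ and $w_1$ that agree around $w_*$, and merge them into one chain. Every $m$-cell containing $w$ has exactly one preimage, so the image of this chain is a coherent orientation at $w$. It equals $\pm o_w$, and we reverse both choices if necessary.
\end{proof}

Call a vertex of $K^{k+1}$ \emph{bad} if it is the image of a singular vertex of $X^k$, or of a vertex of a collision in round $k$. The number $b_k$ of such vertices is at most $2^m(s(X^k)+\mu_k)$. By Theorem~\ref{thm:coarse},
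\begin{equation}\label{eq:bad}
\sum_k2^{mk}\,\E\,b_k\lesssim\mass(A).
\end{equation}
If a vertex of $X^k$ is not sent to a bad vertex of $K^{k+1}$, then Lemma~\ref{lem:inherit} applies to its image at every step of round $k$, by induction on the step.

We now orient all vertices of all $X_t$, working backwards from a time at which $X_t$ is empty. Let $v$ be a vertex of $X_t$, where $k(t)=k$. If the image of $v$ in $K^{k+1}$ is bad, choose any orientation at $v$, taking it coherent if $v$ is regular. Otherwise, take the orientation inherited from $p_t(v)$ by Lemma~\ref{lem:inherit}. In this way every regular vertex receives a coherent orientation.

\begin{definition}
Let $l\ge k$. An $m$-cell of $X^k$ is \emph{$l$-marked} if one of its vertices is sent to a bad vertex of $K^{l+1}$ and one of its edges survives to level $l$. It is \emph{marked} if it is $l$-marked for some $l\ge k$. Let $n_k$ be the number of marked $m$-cells of $X^k$.
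\end{definition}

\begin{lemma}\label{lem:unmarked}
The vertices of an unmarked $m$-cell of $X^k$ are regular, and they all give that cell the same orientation.
\end{lemma}

\begin{proof}
Call an edge of $X_t$ \emph{consistent} if its ends are regular and their orientations agree around it. Consider an edge of $X^l$ neither of whose ends is sent to a bad vertex of $K^{l+1}$, and follow it through round $l$. By Lemma~\ref{lem:step}(a), it stays in the complexes $X_t$ for as long as it survives. If it is collapsed at a step, it is consistent just before that step, by Lemma~\ref{lem:inherit}. If it survives a step and its image is consistent, then it was consistent before the step. Indeed, it lies in a surviving $m$-cell, on which the two inherited orientations agree, and Lemma~\ref{lem:orient} applies.

So an inconsistent edge of $X^l$ either has an end that is sent to a bad vertex of $K^{l+1}$, or survives to an inconsistent edge of $X^{l+1}$. Since $X^l$ is eventually empty, every $m$-cell of $X^k$ that contains an inconsistent edge is marked.
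\end{proof}

\subsubsection{Bounding the number of marked cells}

\begin{lemma}\label{lem:marked}
$\sum_k2^{mk}\,\E\,n_k\lesssim N^m\mass(A)$.
\end{lemma}

\begin{proof}
Fix $l\ge k$ and put $q=2^{l+1-k}$. Describe an $m$-cell of $X^k$ by its lowest vertex $x$ and its direction set $I$. Call two such cells \emph{equivalent} if they have the same $I$, the same coordinates $x_i$ for $i\in I$, and coordinates $x_i$ with the same images at level $l+1$ for $i\notin I$. A cell is \emph{solitary} if it is alone in its class.

We first count the solitary $l$-marked cells. Fix the bad vertex $w$ of $K^{l+1}$, the set $I$, and the direction in $I$ of the surviving edge. The images of the coordinates outside $I$ are prescribed by $w$. So a solitary cell is determined by its coordinates in $I$. In each of these directions, the cell occupies one of $q+1$ consecutive edges. Edges that survive to level $l$ occur with period $q/2$, so there are at most three choices in the distinguished direction. Hence there are at most
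\[
3m\binom Nm(q+1)^{m-1}b_l
\]
solitary $l$-marked cells. After multiplication by $2^{mk}$, this is $\lesssim N^m2^{k-l}\,2^{ml}b_l$.

For the remaining cells, fix $I$. Condition on the rounds before $k$ and on all coins in directions outside $I$. This determines the classes with direction set $I$. Each class survives to level $l+1$ with probability $q^{-m}$, and distinct surviving classes have distinct images. A class of $g$ cells therefore contributes $2^{mk}g$ to the mass of $A^k$, and $2^{mk}(g\bmod2)$ to the conditional expectation of the mass of $A^{l+1}$. For $g\ge2$ we have $g-(g\bmod2)\ge2g/3$. Under the same conditioning, a given cell has an edge that survives to level $l$ with probability at most $m2^{k-l}$. Summing over $I$, we find that $2^{mk}$ times the expected number of nonsolitary $l$-marked cells is at most $\frac32m\,2^{k-l}(M_k-M_{l+1})$.

We now sum over $l\ge k\ge0$. The solitary cells contribute $\lesssim N^m\mass(A)$, by \eqref{eq:bad}. The others contribute $\lesssim\mass(A)$, because
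\[
\sum_{j\ge0}2^{-j}\sum_{k\ge0}(M_k-M_{k+j+1})\le\sum_{j\ge0}2^{-j}(j+1)M_0=4\mass(A).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:modtwo}
Every mod $2$ $m$-cycle $A$ on $K$ is the reduction of an integral cycle $y$ with $\mass(y)\lesssim N^{m+1}\mass(A)$.
\end{lemma}

\begin{proof}
Let $r_k$ be the integral chain obtained by giving each $m$-cell of $X^k$ the orientation assigned to it by its lowest vertex. It reduces to $A^k$, so $\partial r_k$ and $P_kr_k-r_{k+1}$ have even coefficients.

By Lemma~\ref{lem:unmarked}, an $(m-1)$-cell with an unmarked coface has exactly two cofaces. If both are unmarked, $\partial r_k$ vanishes on it. Thus the coefficient of any $(m-1)$-cell in $\partial r_k$ is at most twice its number of marked cofaces in absolute value, and $\mass(\partial r_k)\lesssim2^{(m-1)k}n_k$.

Next let $Q$ be an $m$-cell of $K^{k+1}$ with lowest vertex $w$. Suppose $w$ is not bad. Then $Q$ is the image of at most one $m$-cell of $X^k$, since the first identification of two such cells would be a collision with a vertex over $w$. If there is one, its lowest vertex inherits its orientation from $w$. So $P_kr_k-r_{k+1}$ vanishes on $Q$. If $w$ is bad, all preimages of $Q$ are marked, and the coefficient of $Q$ is at most twice their number in absolute value. Hence $\mass(P_kr_k-r_{k+1})\lesssim2^{mk}n_k$.

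Lemma~\ref{lem:telescope} gives an integral cycle $y$ congruent to $r_0$ mod $2$. By \eqref{eq:roundhomotopy} and Lemma~\ref{lem:marked},
\[
\E\,\mass(y)\lesssim\mass(A)+N\sum_k2^{mk}\,\E\,n_k\lesssim N^{m+1}\mass(A).\qedhere
\]
\end{proof}

\subsubsection{Rounding real coefficients to half-integers}\label{sssec:half}

The next lemma is \cite[Proposition~3.1]{GMRT} with the dependence on $N$ made explicit. The functions $V$, $\ell$, and $B$ in its proof come from that paper.

\begin{lemma}\label{lem:half}
For every $m$-cycle $a$ on $K$ with coefficients in $\R/\Z$, there is a real cycle $z$ with $z\equiv2a\pmod\Z$ and $\mass(z)\lesssim N\mass(a)$.
\end{lemma}

\begin{proof}
Let $V(x)=x(1-x)$ for $0\le x\le\frac12$, and $V(x)=\frac14$ for $x\ge\frac12$. This function is concave and nondecreasing. For $x\in\R/\Z$, we write $V[x]=V(|x|)$. Choose $\alpha$ uniformly in $[\frac18,\frac38]$, independently of the coins. For $x\in[-\frac12,\frac12]$, put
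\[
\ell(x)=\begin{cases}2x,&|x|\le\alpha,\\ 2x-\operatorname{sign}x,&|x|>\alpha.\end{cases}
\]
This defines an odd function $\ell\colon\R/\Z\to\R$ with $\ell(x)\equiv2x$ and $|\ell(x)|\le6\min\{|x|,\frac12-|x|\}$. It satisfies
\begin{equation}\label{eq:carry}
\E_\alpha\bigl|\ell(x)+\ell(y)-\ell(x+y)\bigr|\le64\,\bigl(V[x]+V[y]-V[x+y]\bigr).
\end{equation}
To see this, use symmetry to choose representatives with $0\le x\le y$ and $x+y\le1$. The right side is then $128xy$. The quantity inside the expectation is at most the number of points of $\{\alpha,1-\alpha\}$ in $[0,x]$, plus their number in $[y,x+y]$. Its expectation is at most $8x$, and is zero if $y<\frac1{16}$.

\emph{The rounding error at one cell.} Put $a_0=a$ and $a_{t+1}=p_ta_t$. Let $r_t$ be obtained by applying $\ell$ to the coefficients of $a_t$. Both $\partial r_t$ and $p_tr_t-r_{t+1}$ are integral. For an $(m-1)$-cell $F$ of $K_t$, let $x_1,\dots,x_g\in\R/\Z$ be the coefficients of its cofaces, multiplied by the incidence signs. They sum to zero. Define
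\[
\theta(F)=\tfrac12\sum_n|x_n|,\qquad B(F)=\tfrac12\sum_nV[x_n]-V(\theta(F)).
\]
The triangle inequality gives $|x_n|\le\theta(F)$ for every $n$. We claim that
\begin{equation}\label{eq:branch}
\E_\alpha|\partial r_t(F)|\le128\,B(F).
\end{equation}
If $\theta(F)<\frac12$, the representatives of the $x_n$ in $[-\frac12,\frac12]$ sum to zero in $\R$. The positive ones sum to $\theta(F)$ and the negative ones to $-\theta(F)$. Applying \eqref{eq:carry} repeatedly within each group, and using that $\ell$ is odd, gives \eqref{eq:branch}. If $\theta(F)\ge\frac12$, then
\[
2B(F)\ge\sum_n|x_n|\bigl(\tfrac12-|x_n|\bigr)\ge\tfrac1{24}\sum_n|\ell(x_n)|,
\]
which again gives \eqref{eq:branch}.

\emph{The effect of one step.} For an $m$-cell $Q$ of $K_{t+1}$ that does not span the direction $i$ of the step, put
\[
\delta(Q)=V[a_t(Q_0)]+V[a_t(Q_1)]-V[a_{t+1}(Q)]\ge0 .
\]
Set $\delta(Q)=0$ for all other $m$-cells, and let $\Delta_t=\sum_Q\delta(Q)\vol(Q)$. At step $t$, the expectation of $\sum_QV[a_t(Q)]\vol(Q)$ decreases by exactly $\E\,\Delta_t$. Together with \eqref{eq:carry}, this gives
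\begin{equation}\label{eq:drop}
\sum_t\E\,\mass(p_tr_t-r_{t+1})\le64\sum_t\E\,\Delta_t\le64\mass(a).
\end{equation}

Let $F$ be an $(m-1)$-cell of $K_{t+1}$. If $i\in\dir F$, then $B(F)$ equals the value of $B$ on the preimage of $F$. Otherwise, put $x=|a_t(F_*)|$. We have $\theta(F)\le\theta(F_0)+\theta(F_1)-x$ and $x\le\min\{\theta(F_0),\theta(F_1)\}$. Monotonicity and concavity give $V(\theta(F))+V(x)\le V(\theta(F_0))+V(\theta(F_1))$. The cofaces of $F$ arise from those of $F_0$ and $F_1$ by deleting $F_*$ and adding parallel pairs. Therefore
\[
B(F)\ge B(F_0)+B(F_1)-\tfrac12\sum_{Q\supset F}\delta(Q).
\]
Let $B_t=\sum_FB(F)\vol(F)$, summed over $K_t$. An $m$-cell has $2m$ facets, so
\[
\E\,B_{t+1}\ge\E\,B_t-m2^{-k(t)}\E\,\Delta_t .
\]

\emph{Summing over the steps.} Since $\E\,B_t\le m2^{-k(t)}\mass(a)$ tends to zero, we obtain $\E\,B_t\le m\sum_{u\ge t}2^{-k(u)}\E\,\Delta_u$. By \eqref{eq:homotopy} and \eqref{eq:branch},
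\[
\sum_t\E\,\mass(h_t\partial r_t)\lesssim\sum_t2^{k(t)}\E\,B_t\le2mN\sum_u\E\,\Delta_u\lesssim N\mass(a).
\]
The cycle $z$ of Lemma~\ref{lem:telescope} is congruent to $r_0$, and hence to $2a$. The last estimate, \eqref{eq:drop}, and $\mass(r_0)\le6\mass(a)$ give $\E\,\mass(z)\lesssim N\mass(a)$.
\end{proof}

We can now prove part (a) of Theorem~\ref{thm:round}. Since $\partial S$ is integral, $S\bmod\Z$ is a cycle, and its mass is at most $\mass(S)$. Let $z$ be given by Lemma~\ref{lem:half}. Then $2S-z$ is an integral chain with boundary $2\partial S$ and mass $\lesssim N\mass(S)$. Its reduction mod $2$ is a cycle. Let $y$ be the lift given by Lemma~\ref{lem:modtwo}. The chain
\[
S'=\tfrac12(2S-z-y)
\]
is integral, has boundary $\partial S$, and has mass $\lesssim N^{m+2}\mass(S)=N^{d+3}\mass(S)$.

\subsubsection{Bounding the flat norms of chains and currents}

To prove (b), let $T=U+\partial S$ with $U$ and $S$ real. If $\lambda>1$, then $\mass(T)\le\mass(U)+2m\mass(S)$, so the trivial decomposition suffices. If $\lambda\le1$, put $L=\lceil1/\lambda\rceil$ and consider, on the grid in $\R\times\R^N$, the chain
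\[
\Sigma=[0,L]\times U+\{L\}\times S-\{0\}\times S .
\]
Its boundary is the integral chain $\partial([0,L]\times T)$, and $\mass(\Sigma)=L\mass(U)+2\mass(S)$. By (a), there is an integral chain
\[
\Sigma'=\sum_{n\in\Z}\bigl([n,n+1]\times U_n+\{n\}\times S_n\bigr)
\]
with the same boundary and with $\mass(\Sigma')\lesssim N^{d+3}\mass(\Sigma)$. The part of $\partial\Sigma'$ at height $n$ is $U_{n-1}-U_n+\partial S_n$. It equals $-T$ for $n=0$, and it vanishes for all other $n<L$. Choose $0\le n<L$ with $\mass(U_n)\le\mass(\Sigma')/L$. Summing over heights up to $n$ gives $T=U_n+\partial S'$, where $S'=-\sum_{n'\le n}S_{n'}$. Since $1/L\le\lambda$ and $\lambda L\le2$,
\[
\mass(U_n)+\lambda\mass(S')\le2\lambda\mass(\Sigma')\lesssim N^{d+3}\bigl(\mass(U)+\lambda\mass(S)\bigr).
\]
This proves (b).

For (c), we use the Federer--Fleming deformation theorem \cite[4.2.9]{Federer1969}. For every $\varepsilon>0$ it gives $T=P+Q+\partial R$, where $P$ is an integral chain on a cubical grid of side $\varepsilon$, and $Q$ and $R$ are integral currents with
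\[
\mass(Q)\le\gamma\varepsilon\mass(\partial T),\qquad\mass(R)\le\gamma\varepsilon\mass(T).
\]
The constant $\gamma$ depends on $N$ and $d$, but it plays no role as $\varepsilon\to0$. Both flat norms of $P$ converge to those of $T$. If $T$ is a boundary, then $Q=0$ and both filling masses converge as well. So it suffices to treat $P$. Rescaling changes $\lambda$ and multiplies the real and integral quantities by the same factor, so we may assume that $P$ is a chain on $K$.

It remains to transfer real decompositions from $\R^N$ to $K$. Choose a smooth function $g$ with $g=0$ on $(-\infty,0]$, $g=1$ on $[1,\infty)$, and $0\le g'\le2$. On the line, attach to the vertex $n$ the function $g(x-n+1)-g(x-n)$, and to the edge $[n,n+1]$ the form $g'(x-n)\,dx$. Taking wedge products attaches a smooth form $\omega_\sigma$ to each cell $\sigma$ of $K$. For a normal current $Z$, define
\[
\Pi Z=\sum_\sigma Z(\omega_\sigma)\,\sigma .
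\]
The forms $\omega_\sigma$ are dual to the cells, and exterior differentiation acts on them as the cellular coboundary. Hence $\Pi$ commutes with $\partial$ and fixes chains on $K$.

For any choice of signs, the sum $\sum\pm\omega_\sigma$ over the $j$-cells has $\binom Nj$ coefficients, each bounded by $2^j$. Its comass is therefore at most $2^jN^{j/2}$, and so $\mass(\Pi Z)\le2^jN^{j/2}\mass(Z)$ for $j$-currents $Z$. Applying $\Pi$ to a decomposition or a filling of $P$ gives one on $K$, at the price of a factor $\lesssim N^{(d+1)/2}$. Parts (a) and (b) now give (c), because $d+3+\frac{d+1}2=\frac{3d+7}2$. \qed

\subsection{Comparison of Bounds}

Table~\ref{table:bounds} lists the factors lost in the lifting and rounding problems above. The earlier constants are finite for each $N$, but are stated without a rate of growth.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.25}
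\begin{tabular}{@{}lll@{}}
\toprule
Problem & Earlier bound & Our bound\\
\midrule
Lifting a mod $2$ $(d+1)$-cycle on $K$ & $C(d,N)$ \cite{RYoung} & $C_dN^{d+2}$\\
Integral versus real filling on $K$ & $C(d,N)$ \cite{GMRT} & $C_dN^{d+3}$\\
Integral versus real filling in $\R^N$ & $C(d,N)$ \cite{GMRT} & $C_dN^{(3d+7)/2}$\\
Integral versus real flat norm in $\R^N$ & $C(d,N)$ \cite{GMRT} & $C_dN^{(3d+7)/2}$\\
\bottomrule
\end{tabular}
\caption{Dependence of the bounds on the ambient dimension $N$.}
\label{table:bounds}
\end{table}

The dimension enters our proof in three ways. Each of the two lifting lemmas loses one factor $N$, because a round moves a cell in $N$ directions. Lemma~\ref{lem:marked} loses $\binom N{d+1}$, because it allows cells of every direction set over each bad vertex. The passage from $\R^N$ to the grid loses $\binom N{d+1}^{1/2}$ for fillings. The sum over scales, which is the step that required uniform rectifiability in \cite{RYoung}, loses no power of $N$.

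\section{Discussion}

Theorem~\ref{thm:round} shows that, on a grid, the linear relaxation of the flat norm is accurate up to a factor polynomial in the ambient dimension, however much relative torsion is present. This is not an answer to the question of \cite{IKV} for arbitrary complexes, since our homotopies use the product structure of the grid. We also prove no lower bounds, and the true exponents remain to be determined.

The exponent in part (a) depends on $d$ only through the count of solitary cells in Lemma~\ref{lem:marked}. That count is a worst case bound. Replacing it by an average would require control of the correlation between a vertex being bad and the amount of surface that is sent to it. Is the integrality gap on the grid at most $C_dN$?

The proof of the coarsening theorem uses little more than the removal of parallel families of hyperplanes. It would be interesting to know which other complexes admit such an inequality. It would also be useful to know whether the barcode of Corollary~\ref{cor:barcode} is stable under perturbations that are small in flat norm. Such stability would make it a candidate for the multiscale shape signature asked for in \cite{IKV}.

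\end{document}
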